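\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ques}[equation]{Question}
\newtheorem{assumption}[equation]{Standing Assumptions}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\m{T}}
\renewcommand{\cT}{\mathcal{T}}
\newcommand{\p}{\partial}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}

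\begin{document}

\title{Groups that coarsely embed in hyperbolic $3$--space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a group of type $F$ coarsely embeds in hyperbolic $3$--space if and only if it is virtually Kleinian. The embedding need not be equivariant or quasi-isometric, and no curvature condition is imposed on the group.

The main new tool is a coarse analogue of Whitney's theorem on $3$--connected planar graphs: in the absence of cyclic splittings, the basis of $H^2(G;\Z G)$ supplied by coarse Alexander duality is independent of the embedding. This allows us to recover a Poincar\'e duality pair from a non-equivariant embedding in any uniformly contractible $3$--manifold. When the target is hyperbolic, we transfer its isoperimetric inequality to the group and deduce relative hyperbolicity. The final step uses the recent solution of Cannon's conjecture.
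\end{abstract}

\maketitle

\section{Introduction}

Coarse Alexander duality, introduced by Kapovich--Kleiner \cite{KK05}, computes the large scale homology of the complement of a complex that is coarsely embedded in a contractible manifold. In dimension three its strongest consequences concern orbit maps. A one-ended $2$--dimensional group acting on the manifold permutes the deep components of the complement of an orbit, and the stabilizers of these components make the group into a Poincar\'e duality pair.

A coarse embedding need not come from an action, even when the target is $\Hyp^3$. Torsion-free groups that coarsely embed in $\Hyp^3$ but are not $3$--manifold groups appear in \cite{KK00,HST20}. Using Jordan cycles, Hruska--Stark--Tran \cite{HST} find a $3$--manifold group that coarsely embeds in $\Hyp^3$ but is not Kleinian, and they raise the broader problem of understanding the gap between embeddings and actions. All of these examples embed for the same reason: they have a Kleinian subgroup of finite index. In this article we show that there is no other reason.

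A group is \emph{Kleinian} if it is isomorphic to a discrete subgroup of $\Isom(\Hyp^3)$, and it has \emph{type $F$} if it has a finite classifying space.

\begin{thm}
\label{thm:Main}
A group of type $F$ coarsely embeds in $\Hyp^3$ if and only if it is virtually Kleinian.
\end{thm}

The examples above show that the word ``virtually'' is needed. Since orbit maps of discrete groups are coarse embeddings, the content of the theorem is the forward implication. Together with Thurston's Hyperbolization Theorem, it has the following consequence.

\begin{cor}
If a group of type $F$ with no $\Z^2$ subgroup coarsely embeds in $\Hyp^3$, then it is hyperbolic and it quasi-isometrically embeds in $\Hyp^3$.
\end{cor}

The closest earlier results are theorems on quasi-isometric rigidity. A group quasi-isometric to a finitely generated Kleinian group is virtually Kleinian. This is due to Sullivan, Tukia and Cannon--Cooper for cocompact lattices (see \cite{CC92}), to Schwartz \cite{Sch95} for other lattices, and to Ha\"issinsky--Lecuire \cite{HL20} in general. In that setting the group inherits a relatively hyperbolic structure and a planar boundary from its model. A coarse embedding provides neither, as it may distort distances arbitrarily.

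For coarse embeddings, earlier work excludes particular kinds of groups. Bestvina--Kapovich--Kleiner \cite{BKK02} exclude hyperbolic groups whose boundary contains a nonplanar graph. Hume--Sisto \cite{HS17} exclude $F_2\times\Z$ and solvable groups of exponential growth, and Tessera \cite{Tes20} excludes amenable groups that are not virtually nilpotent. For a group that is assumed to be hyperbolic, Theorem~\ref{thm:Main} can be extracted from \cite{BKK02,KK00,Hai15} and Cannon's conjecture. The main work here is to treat groups about whose geometry nothing is known in advance.

Our proof of Theorem~\ref{thm:Main} uses Cannon's conjecture, which was proved in the recent preprint \cite{OAI26}. It enters exactly once, in Theorem~\ref{thm:Realization}. The next two theorems do not depend on it.

\subsection{Recovering an action from an embedding}

Let $G$ be a one-ended $2$--dimensional group that is coarsely embedded in a contractible $3$--manifold. By coarse Alexander duality, the deep complementary components form an affine basis of $H^2(G;\Z G)$. We call them \emph{faces}, by analogy with the faces of a plane graph. The group acts on $H^2(G;\Z G)$, but it has no obvious reason to preserve this basis. Whitney's theorem says that the faces of a $3$--connected planar graph do not depend on the embedding. We prove a coarse analogue in which cyclic splittings take the place of separating pairs of vertices (Theorem~\ref{thm:Whitney}). Its simplest consequence is the following.

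\begin{thm}
\label{thm:Pair}
Let $G$ be a nontrivial group of type $F$ that does not split over the trivial group or over $\Z$. If $G$ coarsely embeds in a uniformly contractible triangulated $3$--manifold with bounded geometry, then $G$ is a $PD(3)$ group or the group of a $PD(3)$ pair. In particular, $G$ acts freely on a coarse $PD(3)$ space.
\end{thm}

Thus it is no accident that the examples of \cite{KK05,HST20}, which embed but do not act, split over $\Z$.

\subsection{Relative hyperbolicity}

Once the faces are known to be invariant, their frontiers are cosets of surface subgroups. A filling of a loop in $\Hyp^3$ can then be cut along these frontiers and converted into a filling in the group. This leads to the following result.

\begin{thm}
\label{thm:RelHyp}
A group of type $F$ that coarsely embeds in $\Hyp^3$ is hyperbolic relative to a finite, possibly empty, family of virtually $\Z^2$ subgroups.
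\end{thm}

The dimension is essential. Some hyperbolic groups have subgroups of type $F$ that are not hyperbolic \cite{IMM23}. Such a subgroup contains no $\Z^2$, and it coarsely embeds in some $\Hyp^n$ by \cite{BS00}.

\subsection{Directions for future study}

We use the type $F$ hypothesis both to apply duality and to recognize surface groups, and we do not know whether finite presentability would suffice. Our use of the isoperimetric inequality also leaves the following question open.

\begin{ques}
If a group of type $F$ coarsely embeds in the fundamental group of a compact $3$--manifold, is it virtually a $3$--manifold group?
\end{ques}

\subsection{Organization of the paper}

Section~\ref{sec:Faces} introduces faces. Section~\ref{sec:Whitney} proves that they are unique and deduces Theorem~\ref{thm:Pair}. In Section~\ref{sec:Isoperimetry} we show that a group with invariant faces in $\Hyp^3$ is relatively hyperbolic, and in Section~\ref{sec:Pairs} we realize relatively hyperbolic duality pairs by manifolds. Section~\ref{sec:JSJ} applies these results to the vertex groups of the JSJ decomposition. Theorems \ref{thm:Main} and~\ref{thm:RelHyp} are proved in Section~\ref{sec:Assembly}.

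\section{Faces of a coarse embedding}
\label{sec:Faces}

In this section we put coarse Alexander duality into the form that we need. We refer to \cite{KK05,HST} for background.

A \emph{model complex} is a uniformly contractible simplicial complex with bounded geometry, such as the universal cover of a finite simplicial $K(G,1)$. Throughout, $Y$ is a model complex that is a $3$--manifold without boundary. We regard $\Hyp^3$ as such a complex by lifting a triangulation of a closed hyperbolic manifold. A map of chains or cochains is \emph{controlled} if it has bounded displacement and bounded coefficients. The $\ell^1$ norm of a chain is denoted $\norm{\cdot}$.

Poincar\'e duality gives controlled maps $\bar P\colon C_{3-k}(Y)\to C_c^k(Y)$ and $P\colon C_c^k(Y)\to C_{3-k}(Y)$ that are inverse up to controlled homotopy. We think of $\bar P(a)(z)$ as the intersection number of $a$ and $z$. A coarse embedding $f\colon X\to Y$ of a model complex is approximated by a controlled chain map $f_\#$. For each $R$, uniform contractibility of $X$ gives a controlled chain map $\pi$ from the $R$--neighborhood of $f(X)$ back to $X$ such that $\pi f_\#$ is homotopic to the identity by a controlled homotopy.

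\begin{defn}
An \emph{affine basis} of an abelian group $D$ is a subset $\cE\subset D$ such that the natural map $\Z[\cE]_0\to D$ is an isomorphism, where $\Z[\cE]_0$ is the group of formal combinations with coefficient sum zero. The \emph{support} of $d\in D$ is the support of the corresponding combination.

The \emph{depth} of a vertex $y\in Y$ is its distance from $f(X)$. Its \emph{color} is the class
\[
   [f^\#\bar P a]\in H^2_c(X),
\]
where $a$ is an edge path from a fixed base vertex of $Y$ to $y$. As $Y$ is contractible, the color does not depend on $a$. A \emph{face} is a color that occurs at arbitrarily large depth.
\end{defn}

\begin{prop}
\label{prop:Faces}
Suppose $f$ is not coarsely surjective.
\begin{enumerate}
\item The set $\cE$ of faces is an affine basis of $H^2_c(X)$. There is $R_0$ such that the color of every vertex of depth at least $R_0$ is a face, and adjacent vertices of this depth have the same color.
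\item For each $R$ there is $R'$ such that two vertices of depth at least $R'$ with the same color are joined by a path of depth at least $R$.
\item For all $r$ and $R$ there is $r'$ with the following property. If a class is represented within distance $r$ of $x\in X$, then each face in its support is the color of a vertex of depth at least $R$ within distance $r'$ of $f(x)$.
\item If $j\colon X'\to X$ is a coarse embedding of a model complex, then $j^*$ takes the colors of $f$ to those of $fj$, and it takes faces to faces.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Y^R$ be the subcomplex spanned by the vertices of depth at least $R$. For large $R$ the color is locally constant on $Y^R$, and the induced map $\widetilde H_0(Y^R)\to H^2_c(X)$ is the Alexander duality map. By \cite[Thm.~7.7]{KK05} (see \cite[Thm.~5.1]{HST}) these maps form a pro-isomorphism. Hence each is surjective, and for each $R$ there is $R'$ such that the kernel of the map for $R'$ dies in $\widetilde H_0(Y^R)$. This gives (2). It also shows that the colors occurring in $Y^R$ form an affine basis for all large $R$. These bases are nested, so they are equal, which proves (1).

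For (3), let $c$ be a cocycle supported near $x$. Form $\pi^\#c$ on a large neighborhood of $f(X)$ and extend it by zero. The $1$--chain $a=P\pi^\#c$ is supported near $f(x)$, its boundary lies in $Y^R$, and $f^\#\bar Pa$ is cohomologous to $c$. So $[c]$ is a combination of the colors of the vertices in $\p a$. Assertion (4) is immediate from the definitions.
\end{proof}

\begin{lem}
\label{lem:Dimension}
Let $G$ be a group of type $F$ with a coarse embedding $f$ into $Y$. Either $f$ is coarsely surjective and $G$ is a $PD(3)$ group, or $\cd G\le2$. In the second case, the restriction $H^2(G;\Z G)\to H^2(G';\Z G')$ is surjective for each subgroup $G'$ of type $F$.
\end{lem}

\begin{proof}
Let $X$ and $X'$ be model complexes for $G$ and $G'$. If $f$ is coarsely surjective then $H_c^*(X)\cong H^*_c(Y)$. Otherwise coarse Alexander duality gives $H^k_c(X)=0$ for $k\ge3$. In that case the coboundary $C^2_c(X)\to C^3_c(X)$ has an equivariant section $s$ over its image, which extends equivariantly to $C^3_c(X)$. Given a cocycle on $X'$, pull it back to a large neighborhood of $X'$ in $X$ and extend by zero to a cochain $u$. Then $u-s\delta u$ is a cocycle that agrees with $u$ near $X'$.
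\end{proof}

\begin{defn}
An affine basis $\cE$ of a $\Z V$--module $D$ is \emph{invariant} if there is a character $w\colon V\to\{\pm1\}$ such that $g\cE$ is a translate of $w(g)\cE$ for each $g\in V$.
\end{defn}

No nonzero translation preserves an affine basis. So an invariant basis carries an action of $V$, written $g*e$, such that
\[
   g(e-e')=w(g)(g*e-g*e').
\]
Thus $D\cong\Z^w\otimes\Z[\cE]_0$. There are finitely many orbits if $D$ is finitely generated. The following is the Bieri--Eckmann criterion \cite[Thms.~4.2 and~6.2]{BE78}, combined with the classification of $PD(2)$ groups \cite{Eck87}.

\begin{thm}
\label{thm:BE}
Let $V$ be a duality group of dimension two whose dualizing module has an invariant affine basis $\cE$. Then $V$, together with the stabilizers of a set of orbit representatives in $\cE$, is a $PD(3)$ pair with orientation character $w$. These stabilizers are closed surface groups.
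\end{thm}

For such a pair we choose a model complex $X$ containing disjoint planes $F_e$, for $e\in\cE$, that cover the boundary surfaces. Duality gives an exact sequence
\begin{equation}
\label{eqn:Boundary}
   0\longrightarrow H^2_c(X)\longrightarrow\bigoplus_e H^2_c(F_e)\longrightarrow\Z\longrightarrow0
\end{equation}
in which the last map is an isomorphism on each summand. A plane that covers a torus or a Klein bottle is called a \emph{flat}.

\section{Uniqueness of faces}
\label{sec:Whitney}

This section proves the analogue of Whitney's theorem. We work relative to a family of lines so that the result applies to vertex groups of splittings.

\begin{assumption}
\label{ass:Rigid}
Let $V$ be a nontrivial group acting freely and cocompactly on a model complex $X$. Let $L$ be an invariant subcomplex, possibly empty, whose components are lines. We write $\cL$ for the set of these lines and orient them invariantly. We assume that stabilizers of distinct lines intersect trivially. Let $D=H^2_c(X,L)$, and let $c_\ell\in D$ be the image of the generator of $H^1_c(\ell)$. We make two further assumptions.
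\begin{enumerate}
\item[(A1)] $H^k_c(X,L)=0$ for $k\ne2$.
\item[(A2)] Let $t\in V$ be nontrivial. The group $D^t$ of classes fixed by $t$ is infinite cyclic and generated by $c_\ell$ if $t$ stabilizes a line $\ell\in\cL$, and it is zero otherwise.
\end{enumerate}
\end{assumption}

The module $D$ is nonzero and finitely generated. By (A1), the finite free complex $C^*_c(X,L)$ is quasi-isomorphic to $D$ placed in degree two. So equivariant homology and cohomology with coefficients in a module $M$ satisfy
\begin{equation}
\label{eqn:Duality}
   H^k_V(X,L;M)\cong\Tor^{\Z V}_{2-k}(D,M)
   \qquad\text{and}\qquad
   H_2^V(X,L;M)\cong\Hom_V(D,M).
\end{equation}
Under the first isomorphism, the connecting map $H^0_V(L;M)\to H^1_V(X,L;M)$ becomes the map on $\Tor_1$ induced by $\Z[\cL]\to D$, $\ell\mapsto c_\ell$.

\begin{defn}
For a vertex $x$, let $D(x,r)$ be the group of classes represented within distance $r$ of $x$. Given an affine basis $\cE$ of $D$, let $\cE(x,r)$ be the union of the supports of these classes, and let
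\[
   Q_e(r)=\{\,x\mid e\in\cE(x,r)\,\}.
\]
The basis is \emph{local} if, for each $r$, the pairs $(x,e-e')$ with $e,e'\in\cE(x,r)$ lie in finitely many $V$--orbits.
\end{defn}

When $L$ is empty, the faces of a coarse embedding form a local basis. Indeed, by Proposition~\ref{prop:Faces}(3), the difference $e-e'$ is represented by $f^\#\bar Pa$ for a path $a$ of bounded length near $f(x)$.

\begin{lem}
\label{lem:Contact}
Let $\cE$ be a local affine basis.
\begin{enumerate}
\item For each $\ell\in\cL$ we have $c_\ell=e_\ell^+-e_\ell^-$ with $e_\ell^\pm\in\cE$. Distinct lines give distinct pairs.
\item For each $r$ there is $\kappa$ with the following property. If $e\ne e'$, then $Q_e(r)\cap Q_{e'}(r)$ lies within distance $\kappa$ of $\ell$ when $\{e,e'\}=\{e_\ell^+,e_\ell^-\}$, and it has diameter at most $\kappa$ otherwise.
\item For large $r$, no $Q_e(r)$ lies in a bounded neighborhood of a point or of a line in $\cL$.
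\end{enumerate}
\end{lem}

\begin{proof}
We first show that the classes of distinct lines $\ell,\ell'$ are linearly independent. Otherwise some class in $H^1_c(X)$ is nonzero on both lines. The generators $t,t'$ of their stabilizers are then hyperbolic in the Bass--Serre tree of a Grushko decomposition of $V$. The elements $t^nt'^{\,n}$ fix a nonzero class, so they stabilize lines by (A2). For large $n$ their axes in the tree differ from that of $t$ but overlap it in arbitrarily long segments. This is impossible: edge stabilizers are trivial, so only finitely many axes of line stabilizers pass through each edge, and two distinct axes have bounded overlap.

By (A2), the stabilizer of a nonzero class is therefore either trivial or the stabilizer of a line $\ell$, and in the second case the class lies in $\Z c_\ell$. By locality, $Q_e(r)\cap Q_{e'}(r)$ consists of finitely many orbits of the stabilizer of $e-e'$. When this set is nonempty, $e-e'$ lies in one of finitely many $V$--orbits, so the resulting bounds are uniform. If $e$ and $e'$ are distinct elements of the support of $c_\ell$, then the set contains $\ell$ for large $r$. Hence $e-e'\in\Z c_\ell$, and so $c_\ell=\pm(e-e')$. This proves (1) and (2).

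For (3), take $r$ so large that the groups $D(x,r)$ generate $D$, and suppose $Q_e(r)$ lies near $\ell$. The coefficient of $e$ then defines a nonzero homomorphism from $D$ to the module $M$ of functions on $V$ supported in bounded neighborhoods of $\ell$. By \eqref{eqn:Duality} we get $H_2^V(X,L;M)\ne0$. Now $H^V_*(X;M)$ is the homology of locally finite chains supported near $\ell$, which equals $H_*^{lf}(\ell)$. Every other line meets each neighborhood of $\ell$ in a bounded set, so $H_1^V(L;M)=H_1^{lf}(\ell)$ as well. Thus $H_2^V(X,L;M)=0$, a contradiction. The case of a point is the same, with $M=\Z V$.
\end{proof}

\begin{thm}[Uniqueness of faces]
\label{thm:Whitney}
Any two local affine bases of $D$ agree up to sign and translation. Consequently every local affine basis is invariant.
\end{thm}

\begin{proof}
In this proof we tensor all modules with $\Q$. For a module $N$, let $\widehat N$ be the space of functions $\Phi\colon V\to N$ for which the vectors $g^{-1}\Phi(g)$ span a finite dimensional subspace. With $V$ acting by right translation, $\widehat N\cong N\otimes\Q^V$. Concretely, an equivariant chain or cochain with coefficients in $\widehat D$ assigns to each simplex an element of $D(x,r)$, where $x$ is a vertex of the simplex and $r$ does not depend on the simplex.

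\emph{Step 1. The image of $H^1_V(X,L;\widehat D)$ in $H^1_V(X;\widehat D)$ has dimension at most one.}
Fix a local basis $\cE$, and let $\cE^{(2)}$ be the set of ordered pairs of distinct elements. Elements of $D\otimes D$ are matrices indexed by $\cE$ with zero row and column sums. There is an exact sequence
\[
   0\longrightarrow D\otimes D\longrightarrow\Q[\cE^{(2)}]\longrightarrow D\longrightarrow0
\]
in which the first map forgets the diagonal and the second is $(e,e')\mapsto e-e'$. The same holds with any finite subset in place of $\cE$.

Fix a vertex $x_0$. Let $\cF$ be the space of functions $\Phi\colon V\to\Q[\cE^{(2)}]$ such that, for some $r$, each $\Phi(g)$ involves only elements of $\cE(gx_0,r)$. Although $V$ is not yet known to act on $\cE$, it acts on $\cF$ by right translation. By locality we obtain an exact sequence of modules
\[
   0\longrightarrow\widehat{D\otimes D}\longrightarrow\cF\longrightarrow\widehat D\longrightarrow0 .
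\]
By \eqref{eqn:Duality} we have $H_k(V;\widehat D)=H^{2-k}(X,L;\Q)$ and $H_1(V;\widehat{D\otimes D})=H^1_V(X,L;\widehat D)$. So the homology sequence reads
\[
   H^0(X,L;\Q)\longrightarrow H^1_V(X,L;\widehat D)\longrightarrow H_1(V;\cF)\longrightarrow H^1(X,L;\Q).
\]

A $1$--cycle with coefficients in $\cF$ consists of one locally finite $1$--cycle in $X$ for each pair $(e,e')$, supported in $Q_e(r)\cap Q_{e'}(r)$ for a common $r$. By Lemma~\ref{lem:Contact}(2) and uniform contractibility, it is homologous to a cycle of the form
\[
   \sum_\ell \ell\otimes\bigl(a_\ell\,(e_\ell^+,e_\ell^-)+b_\ell\,(e_\ell^-,e_\ell^+)\bigr),
   \qquad a,b\in\Q^\cL .
\]
If $L$ is empty, then $H_1(V;\cF)=0$ and the claim follows.

Otherwise $H^0(X,L;\Q)=0$. The cycle above maps to $\sum(a_\ell-b_\ell)\,\ell\otimes c_\ell$, which is the class of $a-b$ in $H^1(X,L;\Q)=\Q^\cL/\Q$. So $a-b$ is constant for each class coming from $H^1_V(X,L;\widehat D)$. The classes with $a=b$ come from the cycles $-\sum a_\ell\,\ell\otimes c_\ell\otimes c_\ell$. These lie in the image of $H^0_V(L;\widehat D)$, so they die in $H^1_V(X;\widehat D)$. This completes Step~1.

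\emph{Step 2. Comparing two bases.}
For a large $r$, choose $e(x)\in\cE(x,r)$ for each vertex $x$, with $e(x)=e_\ell^+$ when $x\in\ell$. The coboundary of the function $x\mapsto e(x)$ is a cocycle with coefficients in $\widehat D$ that vanishes on $L$. Make the same choice $e'(x)$ for a second local basis $\cE'$. By Step~1, after possibly exchanging the two bases, there are $\beta\in\Q$, $d\in D$ and $r'$ such that
\[
   e(x)-\beta e'(x)-d\in D(x,r')\qquad\text{for all }x .
\]

Let $e'\in\cE'$, and write $p=\beta e'+d$ as an affine combination of $\cE$. For each $x\in Q_{e'}(r)$ the difference $p-e(x)$ lies in $D(x,r'')$, where $r''\ge r$ is independent of $x$. So every element that appears in $p$ belongs to $\cE(x,r'')$ for all $x\in Q_{e'}(r)$. By Lemma~\ref{lem:Contact}(2) and~(3), only one element can appear. Thus $e'\mapsto\beta e'+d$ maps $\cE'$ into $\cE$.

If $\beta=0$, then $d$ belongs to every $\cE(x,r'')$, and any other element of $\cE$ contradicts the same lemma. So $\beta\ne0$, and the map is a bijection between two affine bases of the same integral lattice. Therefore $\beta=\pm1$.

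Finally, $g\cE$ is a local basis for each $g\in V$. Lemma~\ref{lem:Contact} rules out $|\cE|=2$, so $-\cE$ is not a translate of $\cE$. Hence the sign relating $g\cE$ to $\cE$ is unique, and it defines a character.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Pair}]
By Lemma~\ref{lem:Dimension} we may assume $\cd G\le2$. The group $G$ is one-ended, so (A1) holds with $L$ empty.

For $t\ne1$, equation \eqref{eqn:Duality} gives $D^t=H^1_c(X/\langle t\rangle)$. A class in this group lifts to $\delta\phi$, where $\phi(tx)=\phi(x)+k$. If $k\ne0$, then the set $\{\phi>0\}$ has finite coboundary, contradicting one-endedness. So a nonzero class shows that $X/\langle t\rangle$ has more than one end. By the algebraic torus theorem \cite{DS00}, the torsion-free group $G$ then splits over $\Z$ or is a closed surface group, which also splits over $\Z$. Thus (A2) holds.

The faces form a local basis, so Theorems \ref{thm:Whitney} and~\ref{thm:BE} apply. The double of the resulting pair is a $PD(3)$ group of type $F$ containing $G$, and its model complex is a coarse $PD(3)$ space.
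\end{proof}

\section{Transferring the isoperimetric inequality}
\label{sec:Isoperimetry}

From now on $Y=\Hyp^3$. We begin by recording a restriction on subgroups.

\begin{lem}
\label{lem:Small}
Let $A$ be a finitely generated group with $\cd A\le2$ that coarsely embeds in $\Hyp^3$. If $A$ commensurates an infinite cyclic subgroup, then $A$ is cyclic or virtually $\Z^2$.
\end{lem}

\begin{proof}
By Kropholler \cite{Kro90}, $A$ is a generalized Baumslag--Solitar group. If it is neither cyclic nor virtually $\Z^2$, then it contains $F_2\times\Z$ or is solvable of exponential growth. Both cases are excluded by \cite{HS17}.
\end{proof}

\begin{thm}
\label{thm:WeakHyp}
Let $U$ be a one-ended group of type $F$ with $\cd U=2$. Suppose $f\colon U\to\Hyp^3$ is a coarse embedding whose faces form an invariant basis. Then $U$ is hyperbolic relative to a family of virtually $\Z^2$ subgroups.
\end{thm}

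The proof occupies the rest of this section. We may assume that $U$ is not virtually $\Z^2$. By Theorem~\ref{thm:BE}, $U$ is the group of a $PD(3)$ pair, and we choose $X$ with planes $F_e$ as described there.

Stabilizers of distinct flats intersect trivially. Otherwise they are commensurable by Lemma~\ref{lem:Small}, so the two flats define proportional functionals on $H^2_c(X)$. By \eqref{eqn:Boundary} there are then only two planes, and $U$ is virtually $\Z^2$. It follows that for each $r$ there is a bound $\kappa(r)$ on the number of edges of one flat that come within distance $r$ of another. Below, $C$ denotes constants that do not depend on the cycles considered.

\begin{prop}
\label{prop:Transfer}
Every $1$--cycle $\gamma$ in $X$ can be written as
\[
   \gamma=\p z+\sum_j\lambda_j
   \qquad\text{with}\qquad
   \norm{z}+\sum_j\norm{\lambda_j}\le C\norm{\gamma},
\]
where each $\lambda_j$ is a simple loop in a flat.
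\end{prop}

\begin{proof}
Since $\Hyp^3$ has a linear isoperimetric inequality, $f_\#\gamma=\p S$ with $\norm S\le C\norm\gamma$. Fix a large $R$. Let $S_e$ be the part of $S$ made of triangles whose vertices have depth at least $R$ and color $e$, and let $S_0=S-\sum S_e$. The cycles $\p S_e$ have disjoint supports and total norm at most $C\norm\gamma$. They and $S_0$ lie at bounded depth. Applying $\pi$ gives
\[
   \gamma=\p z'+\sum_e\pi\p S_e\qquad\text{with}\qquad\norm{z'}\le C\norm\gamma .
\]

Suppose a vertex of color $e$ lies near $f(x)$. By Proposition~\ref{prop:Faces}(3), so does a vertex whose color is a different face. Hence $e$ is in the support of a class represented near $x$. Such pairs $(x,e)$ lie in finitely many orbits, so $x$ is uniformly close to $F_e$. We may therefore push $\pi\p S_e$ into $F_e$ at linear cost. If $F_e$ is not a flat, fill the resulting cycle in $F_e$ with linear area. If it is a flat, decompose the cycle into simple loops.
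\end{proof}

\begin{lem}
\label{lem:Undistorted}
Flats are quasi-isometrically embedded in $X$.
\end{lem}

\begin{proof}
Let $A\cong\Z^2$ act by translations on a flat $F$. By \eqref{eqn:Boundary}, some compactly supported $2$--cocycle has value one on $F$. The sum $\omega$ of its $A$--translates is a bounded cocycle that descends to a generator of $H^2(X/A)$.

Given $g,h\in A$, the commutator of shortest words for $g$ and $h$ in $U$ defines a loop. Any filling of this loop projects to a cycle in $X/A$ representing $g\wedge h$. By Proposition~\ref{prop:Transfer}, fillings can be chosen with quadratic area. Evaluating $\omega$ gives
\[
   |\det(g,h)|\le C\bigl(|g|_U+|h|_U\bigr)^2 .
\]
Taking $h$ to be the $|g|_U$th power of each basis element of $A$ gives $|g|_A\le C|g|_U$.
\end{proof}

For functions $\phi,\psi$ on the vertices of $X$, let $\phi\,d\psi$ be the $1$--cochain
\[
   xy\longmapsto\tfrac12\bigl(\phi(x)+\phi(y)\bigr)\bigl(\psi(y)-\psi(x)\bigr).
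\]
Its value on the boundary of a triangle is at most $C\operatorname{Lip}(\phi)\operatorname{Lip}(\psi)$. Its value on a simple loop $\lambda$ in a flat is therefore at most $C\operatorname{Lip}(\phi)\operatorname{Lip}(\psi)\norm\lambda^2$.

Fix an asymptotic cone of $X$. A \emph{piece} is a nonempty ultralimit of flats. By Lemma~\ref{lem:Undistorted}, each piece is bi-Lipschitz to a plane.

\begin{lem}
\label{lem:T1}
If $F_n\ne F_n'$ for all $n$, then the corresponding pieces have at most one point in common.
\end{lem}

\begin{proof}
Otherwise there are $x_n,y_n\in F_n$ with $d_n=d(x_n,y_n)\to\infty$, both within distance $o(d_n)$ of $F_n'$. Form a loop $\gamma_n$ of length at most $Cd_n$ from a path in $F_n$, an embedded path in $F'_n$, and two paths of length $o(d_n)$. Put
\[
   \psi=d(x_n,\cdot)\qquad\text{and}\qquad\chi_r=\max\bigl\{0,\,1-d(\cdot,F_n)/r\bigr\}.
\]
The path in $F'_n$ contributes at most $\kappa(r)$ to $\int_{\gamma_n}\chi_r\,d\psi$. So for each fixed $r$ this integral is $d_n+o(d_n)$.

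Fix a large integer $k$. Choose $1=s_0<s_1<\dots<s_k$ with $s_{i+1}\ge k\,\kappa(ks_i)$. Decompose $\gamma_n$ by Proposition~\ref{prop:Transfer}. For some $i<k$, the loops $\lambda_j$ with length in $(s_i,s_{i+1}]$ have total length at most $Cd_n/k$. Take $r=ks_i$, and estimate the integral of $\chi_r\,d\psi$ term by term.
\begin{itemize}
\item The term $\p z$ contributes at most $Cd_n/r$, and loops in $F_n$ contribute zero.
\item A loop $\lambda$ of length at most $s_i$ contributes at most $C\norm\lambda^2/r\le C\norm\lambda/k$.
\item The loops with length in $(s_i,s_{i+1}]$ contribute at most $Cd_n/k$ in total.
\item A longer loop $\lambda$ in another flat contributes at most $\kappa(r)\le\norm\lambda/k$.
\end{itemize}
The total is at most $Cd_n/k$, with $C$ independent of $k$. This is a contradiction for large $k$.
\end{proof}

\begin{lem}
\label{lem:T2}
A simple loop $\gamma$ in the cone that is a concatenation of finitely many bi-Lipschitz arcs lies in a piece.
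\end{lem}

\begin{proof}
Let $d_n$ be the scaling sequence, and write $\gamma$ as an ultralimit of loops $\gamma_n$ of length at most $Cd_n$. Decompose $\gamma_n=\p z_n+\sum_j\lambda_{n,j}$ by Proposition~\ref{prop:Transfer}, listing the loops in order of decreasing length. Then $\norm{\lambda_{n,j}}\le Cd_n/j$. For each $j$, the loops $\lambda_{n,j}$ either escape to infinity or converge to a Lipschitz loop $\lambda_j$ in a piece. The limit loops have finite total length.

Let $\phi$ and $\psi$ be compactly supported Lipschitz functions of the distances to finitely many points of the cone. They are ultralimits of functions on $X$ with Lipschitz constants $O(1/d_n)$. The term $\p z_n$ contributes $O(1/d_n)$ to the integral of $\phi\,d\psi$, the loops with $j>N$ contribute $O(1/N)$, and escaping loops contribute nothing. Therefore
\[
   \int_\gamma\phi\,d\psi=\sum_j\int_{\lambda_j}\phi\,d\psi .
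\]
For fixed $\psi$ both sides are finite signed measures on the union of the loops, so the identity holds for every bounded Borel function $\phi$.

It follows that some piece $F$ meets $\gamma$ in a set of positive length. Take $\phi$ to be the indicator function of $F$. Loops in $F$ contribute zero because they are closed, and the other loops contribute zero by Lemma~\ref{lem:T1}. So $\int_{\gamma\cap F}d\psi=0$. By approximation, this holds for every Lipschitz function $\psi$ on $\gamma$.

Using functions supported in the interior of one arc, we see that each arc either lies in $F$ or meets it in a null set. Using functions supported near the endpoints of the arcs, we see that all arcs lie in $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:WeakHyp}]
Pieces are convex. Indeed, an excursion of a geodesic outside a piece could be closed up by a bi-Lipschitz arc in that piece, contradicting Lemmas \ref{lem:T1} and~\ref{lem:T2}. The same lemmas show that each asymptotic cone is tree-graded with respect to its pieces. By Dru\c{t}u--Osin--Sapir \cite[Thm.~8.5]{DS05}, $U$ is hyperbolic relative to the stabilizers of the flats.
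\end{proof}

\section{Relatively hyperbolic duality pairs}
\label{sec:Pairs}

In this section, $U$ is the group of an orientable $PD(3)$ pair of type $F$ with nonempty boundary. We assume that $U$ is hyperbolic relative to the stabilizers of its flats. The proof of the following proposition pushes cycles to infinity in the manner of Bestvina--Mess \cite{BM91}.

\begin{prop}
\label{prop:Quasiconvex}
The stabilizer of each plane $F_e$ is relatively quasiconvex.
\end{prop}

\begin{proof}
We need only consider planes that are not flats. Let $\widehat X$ be the hyperbolic graph obtained from the $1$--skeleton of $X$ by attaching combinatorial horoballs to the flats \cite{GM08}. Since $U$ is one-ended, $\p\widehat X$ is connected and locally connected \cite{Bow01}.

Suppose the proposition fails. By \cite[\S6]{Hru10} and cocompactness, there are a vertex $p\in X$, non-flat planes $F_{e_n}$ with $d(p,F_{e_n})\to\infty$, and geodesics of $\widehat X$ through $p$ with endpoints $x_n,y_n\in F_{e_n}$. We may assume that $x_n\to\xi$ and $y_n\to\eta$ in $\p\widehat X$, where necessarily $\xi\ne\eta$. Choose a continuous function $h$ on $\widehat X\cup\p\widehat X$ with $h(\xi)=0$ and $h(\eta)=1$. On sets of bounded diameter far from $p$, the oscillation of $h$ is small.

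By \eqref{eqn:Boundary}, the non-flat planes form an affine basis for the compactly supported second cohomology of $X$ relative to the flats. Equivariantly assign a non-flat plane $e(x)$ to each vertex $x$. There are relative cocycles supported uniformly near $x$ that represent $e(x)-e(x')$ when $x'$ is adjacent to $x$, and that represent $e-e(x)$ when $x\in F_e$. Summing these along geodesics of $X$ from $x_n$ and from $y_n$ to $p$ gives two relative cocycles $u_n$ and $u'_n$, both representing $e_n-e(p)$.

The tails of geodesics issuing from $p$ have small Floyd length. By Gerasimov's theorem \cite{Ger12}, they have small diameter in $\widehat X\cup\p\widehat X$. So there is a bounded set $K$ such that, for large $n$, the cocycle $u_n$ is supported in $K\cup\{h<1/4\}$ and $u_n'$ is supported in $K\cup\{h>3/4\}$.

Write $u_n-u_n'=\delta m_n$, where $m_n$ is finitely supported and vanishes on flats. Extend $m_n$ by zero to the horoballs. Let $a_n$ be the locally finite chain of triangles of $F_{e_n}$ having a vertex in $\{h\le1/2\}$. For large $n$ we have
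\[
   m_n(\p a_n)=u_n(a_n)=u_n(F_{e_n})=\pm1 .
\]
We will show that the left side is zero.

Fix a length bound that is large compared with the constants of $\widehat X$, and call loops satisfying it \emph{short}. After enlarging $K$, each $m_n$ vanishes on all short loops in $\Omega=\{1/3<h<2/3\}-K$. Indeed, a short loop on which $m_n$ is nonzero can be projected into $X$ and filled nearby, and the filling must meet the support of $\delta m_n$.

Each vertex $v\in X$ lies uniformly close to a geodesic ray of $\widehat X$ from $p$, with some endpoint $\zeta_v$. Let $\rho_v$ be the path that goes from $v$ to this ray and then follows it to infinity. The function $\phi(v)=m_n(\rho_v)$ has finite support.

Let $vv'$ be an edge of $\p a_n$. It is far from $p$, and $h$ is close to $1/2$ on it. By local connectivity, $\zeta_v$ and $\zeta_{v'}$ are joined by a path $\sigma$ in $\p\widehat X$ whose diameter tends to zero with $n$, uniformly in the edge. So for large $n$ there is a time $R\le d(p,v)$ at which all rays from $p$ to points of $\sigma$ are uniformly close to one vertex $q$, and after which they remain well inside $\Omega$.

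For $\zeta\in\sigma$, evaluate $m_n$ on a path that goes from $q$ to such a ray at time $R$ and then follows the ray to $\zeta$. Rays to sufficiently close points fellow travel until they have left the support of $m_n$, and the ladder between them consists of short loops in $\Omega$. So the value is a locally constant function of $\zeta$, and hence it is constant on $\sigma$. The ladder between the rays to $\zeta_v$ and $\zeta_{v'}$, from time $R$ out to the edge $vv'$, now gives $m_n(vv')=\phi(v)-\phi(v')$. Since $\p a_n$ is a cycle, $m_n(\p a_n)=0$.
\end{proof}

We use Cannon's conjecture in the following form.

\begin{thm}[\cite{OAI26,GMS19}]
\label{thm:Cannon}
Let $W$ be a torsion-free group that is hyperbolic relative to a possibly empty family of $\Z^2$ subgroups, with boundary $S^2$. Then $W$ is the fundamental group of a hyperbolic $3$--manifold of finite volume.
\end{thm}

The case of the empty family is the main theorem of \cite{OAI26}. Groves--Manning--Sisto \cite{GMS19} show that this case implies the relative one.

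\begin{thm}
\label{thm:Realization}
Suppose in addition that the stabilizer of each flat intersects the stabilizer of every other plane trivially. Then the pair is the fundamental group pair of a compact orientable aspherical $3$--manifold.
\end{thm}

\begin{proof}
Along each boundary surface of genus at least two, attach a compact hyperbolic $3$--manifold with connected totally geodesic boundary of that genus. The result is an orientable $PD(3)$ group or a $PD(3)$ pair with toral boundary \cite[\S8]{BE78}. Call its group $W$.

The edge groups of this splitting are malnormal and quasiconvex in the new vertex groups, so the splitting is acylindrical. They are fully quasiconvex in $U$, by Proposition~\ref{prop:Quasiconvex} and the hypothesis. By Dahmani's combination theorem \cite{Dah03}, $W$ is hyperbolic relative to its boundary tori. Its boundary is $S^2$ by \cite{BM91,TW20}, so Theorem~\ref{thm:Cannon} applies. A splitting of a hyperbolic $3$--manifold group over closed orientable surface groups is induced by disjoint incompressible surfaces \cite{Sco72}. Cutting along these surfaces and truncating the cusps gives the required manifold.
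\end{proof}

\section{The cyclic JSJ decomposition}
\label{sec:JSJ}

Throughout this section, $G$ is a one-ended group of type $F$ with $\cd G=2$ that is not a closed surface group, and $f\colon G\to\Hyp^3$ is a coarse embedding. For a subgroup $H$, a set is \emph{$H$--finite} if it lies in finitely many $H$--orbits. An $H$--invariant set of vertices is \emph{$H$--almost invariant} if its coboundary is $H$--finite.

The following form of the JSJ theorem is based on work of Dunwoody--Swenson \cite{DS00} and Scott--Swarup \cite{SS03}. It follows from \cite[Thm.~4.2]{GL10}, which says that each almost invariant set over $\Z$ is equivalent either to a Boolean combination of halfspaces of a JSJ tree or to a set arising from a hanging vertex.

\begin{thm}
\label{thm:JSJ}
There is a minimal $G$--tree $\cT$, possibly a point, with infinite cyclic edge stabilizers, such that each vertex group $V$ is of one of two kinds.
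\begin{enumerate}
\item \textup{(}Hanging\textup{)} $V$ is the fundamental group of a compact surface, and each incident edge group is conjugate into a boundary subgroup.
\item \textup{(}Rigid\textup{)} For each infinite cyclic $H\le G$ and each $H$--almost invariant set $A\subset G$, one of $V\cap A$ and $V-A$ is $H$--finite.
\end{enumerate}
\end{thm}

The vertex groups are finitely presented and of type $FP$. Their finiteness obstructions vanish by Waldhausen's Mayer--Vietoris sequence \cite{Wal78}, so they have type $F$. The same holds for their free factors. We take $X$ to be a corresponding tree of model complexes joined by strips.

\begin{lem}
\label{lem:Halfspace}
Suppose $X=B\cup B^*$, where $B$ and $B^*$ are subcomplexes that meet in a line $\ell$ and are invariant under a cyclic group acting cocompactly on $\ell$. If $B$ is not contained in a bounded neighborhood of $\ell$, then $H^1_c(B)=0$.
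\end{lem}

\begin{proof}
Since $G$ is one-ended, the Mayer--Vietoris sequence embeds $H^1_c(B)$ in $H^1_c(\ell)=\Z$. If it is nonzero, then $B$ has exactly two ends, namely those of $\ell$. A finite set separating these ends and a distant translate of it bound a finite region whose translates cover $B$. This contradicts the hypothesis.
\end{proof}

\subsection{Euclidean planes have a thin side}

A coarse embedding of the plane has exactly two faces, which we call its \emph{sides}.

\begin{lem}
\label{lem:Flow}
Let $g\colon\R^2\to\Hyp^3$ be a coarse embedding, and let $R_0$ be as in Proposition~\ref{prop:Faces}. There is no family of bi-infinite edge paths $\alpha_s$, for $s\in\Z^2$, with both of the following properties.
\begin{enumerate}
\item Each edge is traversed a bounded number of times by the family.
\item Each $\alpha_s$ consists of a path of bounded length near $g(s)$ and two rays of depth at least $R_0$ that lie on opposite sides.
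\end{enumerate}
\end{lem}

\begin{proof}
Orient all of the paths from the first side to the second. Their sum is dual to a bounded $2$--cocycle on $\Hyp^3$ whose value on the image of an $n\times n$ square is $\pm n^2+O(n)$. But the boundary of this image bounds a chain of norm $O(n)$, and the cocycle has the same value on that chain.
\end{proof}

The next proof uses the linking that underlies the Jordan cycles of \cite{KK05,HST}.

\begin{prop}
\label{prop:Slope}
Let $T\cong\Z^2$ fix a vertex $v$ of $\cT$, and suppose a nontrivial element $a\in T$ fixes an edge at $v$. Then every element of $T$ that fixes an edge has a power in $\langle a\rangle$. If $v$ is rigid, then $T$ has finite index in its stabilizer.
\end{prop}

\begin{proof}
Let $\Pi$ be the image of a $T$--equivariant map of the plane into the vertex space of $v$. For large $R$, consider the components of $X-N_R(\Pi)$. There are finitely many $T$--orbits of components, and each component maps to one side of $f(\Pi)$. A component is \emph{deep} if it is not contained in a bounded neighborhood of $\Pi$. Since $G$ is one-ended, each deep component has nontrivial stabilizer in $T$.

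We claim that this stabilizer is commensurable with $\langle a\rangle$. Let $\ell$ be the core line of the strip fixed by $a$, and let $B$ be the half of $X$ beyond $\ell$. Then $B$ contains finitely many deep components, and their stabilizers are commensurable with $\langle a\rangle$. Suppose that some deep component $Z$ is stabilized by an element $b$ independent of $a$. It is disjoint from all $T$--translates of $B$, and it contains a $b$--invariant line $\lambda$.

We first show that some deep component of $B$ lies on the side opposite to $Z$. Suppose instead that they all lie with $Z$ on the positive side. Take a long segment of $f(\lambda)$ whose endpoints are far from $f(\ell)$ in opposite directions. By Proposition~\ref{prop:Faces}(3), we can join each endpoint to a very deep point on the negative side by a path whose length is bounded independently of the segment. By Proposition~\ref{prop:Faces}(2), we can join these two points by a very deep path. The resulting loop stays away from $f(B)$.

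By Lemma~\ref{lem:Halfspace}, $\ell$ bounds a locally finite rational chain in $B$. Add to it a strip from $\ell$ to an axis of $a$ in $\Pi$, together with a halfplane of $\Pi$. This gives a locally finite $2$--cycle. The loop meets the image of this cycle only along one of its two connecting paths, with intersection number $\pm1$. That is impossible for a closed loop in $\Hyp^3$.

In $Z$ and in each deep component of $B$, choose a ray that projects to an embedded ray in $X/T$. The argument above applies to $sB$ and $sZ$ for every $s\in T$. So for each $s$, two of the $s$--translates of the chosen rays lie on opposite sides. Their images contradict Lemma~\ref{lem:Flow}, and the claim is proved.

If $b\in T$ is nontrivial and fixes an edge, then it fixes an edge at $v$. A power of $b$ stabilizes a deep component beyond that edge, so the first assertion follows. Now let $v$ be rigid, with group $V$. Each deep component is almost invariant over a subgroup of $\langle a\rangle$, and it is disjoint from some of its $T$--translates. By rigidity, it meets $V$ in an $\langle a\rangle$--finite set. Hence $V$ is $T$--finite.
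\end{proof}

\subsection{Rigid vertex groups}

Fix a rigid vertex group $V$ that is not virtually abelian. By Lemma~\ref{lem:Small} and Proposition~\ref{prop:Slope}, the commensurator in $V$ of each incident edge group is locally cyclic. Call the edge \emph{good} if this commensurator is cyclic, and \emph{bad} otherwise. We will see that bad edges do not occur.

We arrange that the strips incident to the vertex space $X_V$ are attached along disjoint lines in $X_V$. We use one \emph{good line} for each cyclic commensurator, with that commensurator as its stabilizer, and one \emph{bad line} for each bad edge. Let $\cL$ be the set of good lines, and let $L$ be their union. For each line $\ell$, let $B_\ell$ be the union of $\ell$ and the parts of $X$ attached along it. Each $B_\ell$ is one-ended by Lemma~\ref{lem:Halfspace}. Put
\[
   X'=X_V\cup\bigcup_{\ell\in\cL}B_\ell .
\]
The complexes $X'$ and $B_\ell$ are model complexes, and they are coarsely embedded in $X$.

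\begin{lem}
\label{lem:Functions}
Let $H\le V$ be cyclic, possibly trivial. Let $\phi$ be an integer valued function on the vertices of $X'$ such that $\delta\phi$ is $H$--invariant with $H$--finite support. Then $\phi$ is constant outside the union of an $H$--finite set and, if $H$ is nontrivial and stabilizes some $\ell\in\cL$, the set $B_\ell$.
\end{lem}

\begin{proof}
Let $\ell'$ be a bad line. Its translates under its commensurator are parallel to it, and they lie in infinitely many $H$--orbits. So $\phi$ is constant on one of them. If $\ell'$ is $H$--finite, it follows that $\phi$ is $H$--invariant. If not, then $\ell'$ diverges from the support of $\delta\phi$, and it follows that $\phi$ has the same value at both ends of $\ell'$. Only finitely many $H$--orbits of lines meet that support. So after an equivariant change on an $H$--finite set, $\phi$ is constant on every bad line. It then extends by constants to all of $X$.

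If $H$ is trivial, the conclusion follows because $G$ is one-ended. Otherwise $\phi$ is $H$--invariant, since if it were not, the set $\{\phi>0\}$ would have finite coboundary and separate two ends of $X$. Its finitely many level sets are $H$--almost invariant. By rigidity, $\phi$ is constant on $X_V$ outside an $H$--finite set.

If $\ell\in\cL$ is not stabilized by $H$, then the one-ended complex $B_\ell$ meets the support of $\delta\phi$ in a finite set. So $\phi$ equals the same constant outside a finite subset of $B_\ell$. This subset is empty for all but finitely many $H$--orbits of lines.
\end{proof}

\begin{prop}
\label{prop:VertexFaces}
The pair $(X_V,L)$ satisfies Standing Assumptions~\ref{ass:Rigid}. The group $D=H^2_c(X_V,L)$ embeds in $H^2_c(X')$, and a subset $\cE_V$ of the faces of $f|_{X'}$ is, after translation, a local affine basis of $D$.
\end{prop}

\begin{proof}
Lemma~\ref{lem:Functions} with $H$ trivial gives $H^1_c(X')=0$. Consider the exact sequence of $X'$ relative to the union of the $B_\ell$. Together with Lemma~\ref{lem:Halfspace} and the bound $\cd V\le2$, it gives (A1) and an exact sequence
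\[
   0\longrightarrow D\longrightarrow H^2_c(X')\longrightarrow\bigoplus_{\ell\in\cL}H^2_c(B_\ell).
\]

Let $H=\langle t\rangle$ be nontrivial. By \eqref{eqn:Duality} we have $D^t=H^1_c(X_V/H,L/H)$. A class in this group lifts to $\delta\phi$, where $\phi$ is constant on each good line. Extend $\phi$ by constants to $X'$ and apply Lemma~\ref{lem:Functions}. If $t$ stabilizes no good line, the class is zero. If $t$ stabilizes $\ell$, the class is a multiple of the coboundary of the indicator function of $\ell$. That coboundary corresponds to $c_\ell$, and it has infinite order because $X_V/H$ is not compact. This proves (A2).

Fix $\ell\in\cL$. For each $R$, apply Lemma~\ref{lem:Functions} to the indicator function of a deep component of $X'-N_R(B_\ell)$. It shows that this component contains all points sufficiently far from $B_\ell$. The images of these points therefore have a single color $e_\ell$ with respect to $f|_{B_\ell}$.

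Suppose two faces of $X'$ restrict to the same face $\bar e\ne e_\ell$ of $B_\ell$. By Proposition~\ref{prop:Faces}(2), vertices of these two colors are joined by a path that is very far from $f(B_\ell)$. This path has color $\bar e$ with respect to $B_\ell$, so it cannot come near $f(X')$. Hence the two faces are equal.

It follows that the kernel of $H^2_c(X')\to H^2_c(B_\ell)$ consists of the combinations of faces that restrict to $e_\ell$. Therefore $D=\Z[\cE_V]_0$, where $\cE_V$ is the set of faces that restrict to $e_\ell$ for every $\ell\in\cL$. Locality follows from Proposition~\ref{prop:Faces}(3), applied to $X'$.
\end{proof}

By Theorem~\ref{thm:Whitney}, $V$ acts on $\cE_V$, with an associated character $w$.

\begin{prop}
\label{prop:VertexHyp}
The group $V$ is hyperbolic relative to virtually $\Z^2$ subgroups, and there are no bad edges. If $T\cong\Z^2$ lies in $\ker w$, then $T$ fixes an element of $\cE_V$, and no nontrivial element of $T$ fixes any other.
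\end{prop}

\begin{proof}
Let $U$ be a one-ended factor in a Grushko decomposition of $V$. The restriction $D\to H^2(U;\Z U)$ is surjective and $U$--equivariant. It takes $\cE_V$ into the set of faces of $f|_U$, and hence onto it. So these faces form an invariant basis, and Theorem~\ref{thm:WeakHyp} applies to $U$. This proves the first assertion. Locally cyclic subgroups of such a relatively hyperbolic group are cyclic, so every edge is good.

A nontrivial element $t\in T$ stabilizes no line. By (A2) it fixes at most one element of $\cE_V$, and $T$ fixes that element if it exists. So it remains to show that $T$ does not act freely on $\cE_V$.

Suppose it does. By Lemma~\ref{lem:Dimension}, there are $e,e'\in\cE_V$ that restrict to opposite sides of $f(T)$. For each $s\in T$, the faces $s*e$ and $s*e'$ also restrict to opposite sides, and they lie in the support of $s(e-e')$. By Proposition~\ref{prop:Faces}, there are embedded rays of these two colors that start near $f(s)$ and stay at large depth. Rays of different colors are disjoint, and each color is used at most twice. This contradicts Lemma~\ref{lem:Flow}.
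\end{proof}

\begin{defn}
A group $V$ with a conjugation invariant family of cyclic subgroups $E$ is \emph{virtually geometric} if some normal subgroup $V_0$ of finite index is the fundamental group of a compact orientable aspherical $3$--manifold $M_0$ with the following properties.
\begin{enumerate}
\item Each $\Z^2$ subgroup of $V_0$ is conjugate into the group of a boundary torus.
\item The conjugacy classes of the groups $E\cap V_0$ are represented by disjoint simple closed curves on the other components of $\p M_0$.
\end{enumerate}
\end{defn}

\begin{thm}
\label{thm:VertexGeometric}
The group $V$, with the stabilizers of the lines in $\cL$, is virtually geometric.
\end{thm}

\begin{proof}
If $\cL$ is empty, let $V^\sharp=V$. Otherwise let $V^\sharp$ be the fundamental group of the double of $X_V/V$ along $L/V$. Its universal cover $X^\sharp$ is a tree of copies $X_u$ of $X_V$, glued in pairs along lines. Write $D_u$ and $\cE_u$ for the corresponding copies of $D$ and $\cE_V$. The exact sequence of $X^\sharp$ relative to its lines is
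\[
   0\longrightarrow H^1_c(X^\sharp)\longrightarrow\bigoplus_\ell\Z\longrightarrow\bigoplus_uD_u\longrightarrow H^2_c(X^\sharp)\longrightarrow0 ,
\]
where a line maps to the sum of its classes $c_\ell$ in the two adjacent copies. The middle map is injective, as one sees at a leaf of a finite subtree.

Form $\cE^\sharp$ from the disjoint union of the sets $\cE_u$ by identifying, for each line $\ell$, the faces $e_\ell^\pm$ with their mirror images across $\ell$. Extend $w$ symmetrically to $V^\sharp$, and give opposite signs to the two halves of the double. Induction over finite subtrees then shows that
\[
   H^2_c(X^\sharp)\cong\Z^w\otimes\Z[\cE^\sharp]_0 .
\]
By Theorem~\ref{thm:BE}, the kernel $U$ of $w$ in $V^\sharp$ is the group of an orientable $PD(3)$ pair.

The line stabilizers form a malnormal family of loxodromic subgroups of $V$. By \cite{Dah03}, $V^\sharp$ is hyperbolic relative to the peripheral subgroups of its vertex groups. A nontrivial parabolic element fixes a unique vertex $u$ of the tree, so any face that it fixes belongs to $\cE_u$. Proposition~\ref{prop:VertexHyp} now shows that the peripheral subgroups of $U$ are exactly the stabilizers of the flats, and that these intersect the stabilizers of other planes trivially. By Theorem~\ref{thm:Realization}, the pair is realized by a compact $3$--manifold $M$.

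The stabilizer in $U$ of a line $\ell$ fixes both faces $e^\pm_\ell$. For $e\in\cE^\sharp$, the vertices $u$ with $e\in\cE_u$ span a subtree on which the surface group stabilizing $e$ acts cocompactly, with these line stabilizers as edge groups. The subtree has no vertex of valence one, since by Lemma~\ref{lem:Contact}(3) the stabilizer in $V$ of a face is not contained in the stabilizer of a line. So the action is minimal. It is therefore dual to a family of disjoint simple closed curves \cite[Thm.~III.2.6]{MS84}. Choosing one such curve for each $U$--orbit of lines, we represent all line stabilizers by disjoint simple closed curves in $\p M$.

Let $V_0=V\cap U$. In the corresponding cover of $M$, take the closed lifts of these curves that belong to the lines of $X_V$, together with the finitely many boundary tori. The relative core theorem \cite{McC86} gives a compact core $M_0$ whose boundary contains the tori and annular neighborhoods of the curves. This core has the required properties.
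\end{proof}

\section{Assembling the pieces}
\label{sec:Assembly}

We first treat one-ended groups. The finite cover argument is of the kind used in \cite{Hai15,HL20,HST20}.

\begin{prop}
\label{prop:OneEnded}
Theorems \ref{thm:Main} and~\ref{thm:RelHyp} hold for one-ended groups.
\end{prop}

\begin{proof}
If the embedding is coarsely surjective, then $G$ is quasi-isometric to $\Hyp^3$, so it is virtually a cocompact lattice \cite{CC92}. The case of a closed surface group is clear. By Lemma~\ref{lem:Dimension}, we may therefore assume that we are in the setting of Section~\ref{sec:JSJ}. If $\cT$ is a point, apply Proposition~\ref{prop:VertexHyp}, Theorem~\ref{thm:VertexGeometric} and the Hyperbolization Theorem \cite{Kap01}.

Otherwise, replace $\cT$ by its tree of cylinders for commensurability \cite{GL10}. A \emph{cylinder} is the subtree of all edges whose stabilizers lie in one commensurability class. The new tree is bipartite. Its vertices are the cylinders and the vertices of $\cT$ that lie in at least two cylinders.

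By Proposition~\ref{prop:Slope}, a virtually abelian vertex of $\cT$ lies in only one cylinder. So each surviving vertex group $V$ is hanging or rigid and is not virtually abelian. Its new edge groups are the commensurators in $V$ of the old ones. They are cyclic, and they form a malnormal family of loxodromic subgroups. With these subgroups $V$ is virtually geometric, by Theorem~\ref{thm:VertexGeometric} in the rigid case and by thickening the surface in the hanging case.

Since the edge groups are cyclic, the stabilizer $A$ of a cylinder is finitely generated. By Lemma~\ref{lem:Small} it is cyclic or virtually $\Z^2$. Adding the edge groups to the peripheral structure of each $V$ and applying \cite{Dah03}, we see that $G$ is hyperbolic relative to cyclic and virtually $\Z^2$ subgroups. The cyclic ones may be omitted. This proves Theorem~\ref{thm:RelHyp} for $G$, and this part does not use Theorem~\ref{thm:VertexGeometric}.

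For each $A$, choose a free abelian normal subgroup $A_0$ of finite index. Replacing $A_0$ by a power, we may assume that it meets all incident edge groups in the same direct factor $Z_A$ of $A_0$, and that $Z_A$ lies in the subgroups $V_0$ of all adjacent vertices. We make these choices equivariantly. Let $n$ be large, and write $A_0^n$ and $Z_A^n$ for the subgroups of $n$th powers.

We claim that each $V$ has a normal subgroup $V_1\le V_0$ of finite index that meets each incident edge group $E$ exactly in the corresponding $Z_A^n$. By the Dehn filling theorem \cite{Osi07,GM08}, each finite group $(E\cap V_0)/Z_A^n$ injects into the quotient of $V_0$ by all of the subgroups $Z_A^n$. This quotient is the fundamental group of the compact orbifold obtained from $M_0$ by attaching orbifold $2$--handles along the given curves. Its local groups inject, so the orbifold is good. It therefore has a finite regular manifold cover \cite[Cor.~1.3]{BLP05}. Take the preimage in $V_0$ of the group of this cover, and let $V_1$ be the intersection of its $V$--conjugates.

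The finite groups $V/V_1$ and $A/A_0^n$ form a graph of groups whose fundamental group is a virtually free quotient of $G$. So $G$ has a normal subgroup $G_1$ of finite index that meets the vertex groups in the subgroups $V_1$ and $A_0^n$.

We realize $V_1$ by the corresponding cover of $M_0$. Its incident edge groups are carried by disjoint boundary annuli. We realize $A_0^n$ by $S^1\times D^2$ or by $T^2\times[0,1]$. Its incident edge groups all equal the direct factor $Z_A^n$, so they are carried by disjoint parallel annuli on a single boundary torus. Gluing along the annuli gives a compact aspherical $3$--manifold with nonempty boundary and fundamental group $G_1$.

The splitting is acylindrical, so each $\Z^2$ subgroup of $G_1$ fixes a vertex. It is then carried by a boundary torus. By the Hyperbolization Theorem, the orientation subgroup of $G_1$ is Kleinian.
\end{proof}

A free product of Kleinian groups fails to be virtually Kleinian when one factor is a lattice. We exclude this case by a non-equivariant version of the growth gap argument of Dal'bo--Otal--Peign\'e \cite{DOP00}.

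\begin{prop}
\label{prop:Lattice}
If $\Gamma$ is a torsion-free lattice in $\Isom(\Hyp^3)$, then $\Gamma*\Z$ does not coarsely embed in $\Hyp^3$.
\end{prop}

\begin{proof}
Balls of radius $r$ in $\Hyp^3$ have volume $O(e^{2r})$. So for any coarse embedding $h$ of a finitely generated group, any nonempty finite subset $S$ and any point $o$,
\begin{equation}
\label{eqn:Packing}
   \sum_{s\in S}e^{-2d(o,h(s))}\le C\bigl(1+\log|S|\bigr).
\end{equation}

We claim that $\sum_{\gamma\in\Gamma}e^{-2d(o,h(\gamma))}$ diverges for every coarse embedding $h$ of $\Gamma$. The group $\Gamma$ is nonamenable, and its first $\ell^2$--Betti number vanishes \cite{LL95}. So every function on $\Gamma$ with $\ell^2$ gradient differs from a constant by an $\ell^2$ function \cite{BV97}, and $\norm\phi_2\le C\norm{d\phi}_2$ for finitely supported $\phi$.

Suppose the series converges, and use the ball model centered at $o$. The Euclidean coordinates of $h$ then have $\ell^2$ gradient, so $h(\gamma)$ converges to a point $\xi\in S^2$ as $\gamma\to\infty$. Let $N_k$ be the number of $\gamma$ with $|h(\gamma)-\xi|\ge2^{-k}$. These numbers are finite and tend to infinity.

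Let $\phi_k$ be a function of the Euclidean distance to $\xi$ that is $2^{k+1}$--Lipschitz, equals one at distance at least $2^{-k}$, and vanishes at distance at most $2^{-k-1}$. Then
\[
   N_k\le C\norm{d(\phi_k\circ h)}_2^2 .
\]
Convergence of the series bounds the right side by $C4^k$. On the other hand, the hyperbolic gradient of $\phi_k$ is at most $Ce^{-d(o_k,\cdot)}$, where $o_k=(1-2^{-k})\xi$. So \eqref{eqn:Packing} bounds the right side by $C(1+\log N_{k+1})$. The second bound forces $N_{k+1}\ge8N_k$ for all large $k$, which contradicts the first. The claim follows.

Now let $f$ be a coarse embedding of $\Gamma*\langle\tau\rangle$, and suppose that $d\bigl(f(g),f(g\tau)\bigr)\le\Lambda$ for all $g$. Up to isometries of $\Hyp^3$, the maps $\gamma\mapsto f(g\gamma)$ form a precompact family under pointwise convergence, and all limits are coarse embeddings of $\Gamma$. By the claim and compactness, there is a finite set $S\subset\Gamma$ such that
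\[
   \sum_{s\in S}e^{-2d(f(g),f(gs))}\ge2e^{2\Lambda}\qquad\text{for all }g .
\]
The $|S|^n$ elements $g=s_1\tau s_2\tau\cdots s_n\tau$, with $s_i\in S$, are distinct. By the triangle inequality and induction, the sum of $e^{-2d(f(1),f(g))}$ over these elements is at least $2^n$. By \eqref{eqn:Packing} it is $O(n)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:Main} and~\ref{thm:RelHyp}]
Suppose $G$ has type $F$ and coarsely embeds in $\Hyp^3$. It is a free product of a free group and finitely many one-ended groups of type $F$, to each of which Proposition~\ref{prop:OneEnded} applies. Theorem~\ref{thm:RelHyp} follows at once.

Some subgroup of finite index in $G$ is a free product of finitely generated torsion-free groups of orientation preserving isometries of $\Hyp^3$, each of them discrete. If there is more than one nontrivial factor, then by Proposition~\ref{prop:Lattice} no factor is isomorphic to a lattice. By hyperbolization, each factor can then be realized as a Kleinian group with nonempty domain of discontinuity. Their free product is Kleinian by the Klein combination theorem (see \cite{Kap01}).

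Conversely, an orbit map of a Kleinian subgroup of finite index gives a coarse embedding of $G$ in $\Hyp^3$.
\end{proof}

\end{document}
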